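# Gaussian decoupling of log-concave integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper computes the leading exponential order of $\int \exp\{-\Phi(x,Ax)\}\,dx$, where $A$ is a large Gaussian matrix and $\Phi$ is convex. The corresponding minimisation problem is solved for general convex functions by the convex Gaussian min-max theorem, whereas replica symmetric formulae for the integral have relied on a product structure. We remove this restriction. The potential may be non-separable, non-differentiable and infinite-valued, it may couple its two arguments, and $x$ may have several columns. If $\Phi$ is strongly convex in $x$ and is smoothed in its second argument by a Gaussian kernel, the replica symmetric equations have exactly one solution. This solution gives the free energy with bias $O(1/n)$ and determines all Lipschitz statistics of the measure. Under a feasibility condition the smoothing can be removed from the free energy. We apply the results to Bayesian regression with total-variation and nuclear-norm priors, and to the volume of random sections of proportional dimension of general convex bodies.

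## 1 Introduction

Many questions in high-dimensional statistics and geometry concern a convex function of a vector $x$ and of its image $Ax$ under a random matrix. When the question is to minimise this function, there is a general answer. Gordon's (1985) comparison inequality, sharpened by convex duality into the convex Gaussian min-max theorem (Stojnic 2013; Thrampoulidis et al. 2015), replaces $A$ by two Gaussian vectors. The result can be expressed through expected Moreau envelopes, and it requires neither smoothness nor separability (Thrampoulidis et al. 2018). Approximate message passing also extends to non-separable functions (Berthier et al. 2020).

Much less is known when the question is to integrate, as it is for posterior distributions, marginal likelihoods and volumes. Gardner (1988) predicted the volume of a random intersection of half-spaces with a sphere. Her formula was proved in the convex regime by Shcherbina & Tirozzi (2003); see also Talagrand (2011). Barbier et al. (2021) treated regression with a Gaussian prior and a separable convex loss, and Fan et al. (2025) studied misspecified product priors. These analyses use the product structure of the model. Barbier et al. (2022) proved concentration of overlaps for general log-concave measures, which does not by itself identify the limits. Well-specified Bayesian models have an additional symmetry (Barbier et al. 2019), but it is absent when the signal is fixed.

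The geometric problem is in a similar state. Sharp limit theorems for volumes of random sections are available for $\ell_p$ balls in fixed codimension (Adamczak et al. 2024). For general bodies there are bounds on average sections (Dafnis & Paouris 2012), which do not identify the exponential order exactly.

In this paper we prove a decoupling theorem for integrals with general convex potentials (Theorems 3.3 and 3.4) and deduce a formula for the volume of random sections (Theorem 4.1). To the best of our knowledge, neither was previously available without a product structure or a symmetry assumption.

We use the interpolation of Guerra (2001), in the form that Talagrand (2011, Ch. 2) gives it for perceptrons. The use of log-concavity to control overlaps goes back to Shcherbina and Tirozzi, and the idea of following the overlap error along the interpolation to Latała (see Talagrand 2011, §1.4). The point here is that the derivative of this error is a covariance under a strongly log-concave measure. A Poincaré inequality therefore closes the estimate without any smallness or structural assumption.

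Section 2 introduces the potentials and the two measures that we compare. Section 3.1 analyses the interpolation between them, and Section 3.2 derives the main results. The applications are in Section 4, and Section 5 discusses limitations.

## 2 Definitions and notations

### 2.1 Convex analysis

Fix $r\ge1$, let $x\in\mathbb R^{n\times r}$ and $y\in\mathbb R^{m\times r}$, and put $\alpha=m/n$. We write $a\cdot b=\operatorname{tr}(a^Tb)$ and $|a|^2=a\cdot a$. The operator norm is $\|\cdot\|$, the function $\iota_K$ is $0$ on $K$ and $+\infty$ elsewhere, and $\varphi_\sigma$ is the centred Gaussian density with covariance $\sigma I$.

**Definition 2.1. Proximity mapping.** For a proper, convex and lower semicontinuous $\Phi$, let
$$\operatorname{prox}_\Phi(w)=\operatorname*{argmin}_{w'}\ \Phi(w')+|w'-w|^2/2$$
(Moreau 1965). This mapping is non-expansive, and $w-\operatorname{prox}_\Phi(w)$ is a subgradient of $\Phi$ at $\operatorname{prox}_\Phi(w)$.

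**Definition 2.2. Class of potentials $\mathcal K(\kappa,L)$.** Let $\kappa>0$, $L\ge1$ and $m\le Ln$. A proper lower semicontinuous function $\Phi(x,y)$ belongs to $\mathcal K(\kappa,L)$ if $\Phi(x,y)-\kappa|x|^2/2$ is jointly convex and
$$|\operatorname{prox}_\Phi(0)|\le L\sqrt n .$$
We denote by $\nu$ the measure with density $e^{-\Phi}$ with respect to Lebesgue measure on the affine hull of the domain of $\Phi$.

Consider a random vector $w\in\mathbb R^N$ with density proportional to $e^{-V}$ on an affine subspace, where $V-c|w|^2/2$ is convex. We use three standard properties.

1. *Poincaré inequality:* $\operatorname{Var}F\le \mathbb E|\nabla F|^2/c$, and the same holds for functions of independent copies of $w$. In particular, $|\operatorname{Cov}(F,w)|^2\le \operatorname{Var}(F)/c$.
2. *Marginals:* if $w=(w_1,w_2)$ and $V-c'|w_1|^2/2$ is convex, then $\operatorname{Cov}(w_1)\preceq I/c'$.
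3. *Localisation:* if $p\in\partial V(w_0)$, then for $a\ge0$
$$\mathbb P\{|w-w_0|\ge |p|/c+\sqrt{N/c}+a\}\le e^{-ca^2/2}.$$

Property 1 is due to Brascamp & Lieb (1976), and Property 2 follows from it and the theorem of Prékopa (1973). For Property 3, the mode $w^*$ satisfies $|w^*-w_0|\le|p|/c$ and $\mathbb E|w-w^*|^2\le N/c$ (Durmus & Moulines 2019). Gaussian concentration (Bakry et al. 2014) then gives the bound. Non-smooth potentials are covered by replacing $V-c|w|^2/2$ with its Moreau envelope and letting the smoothing parameter tend to zero.

### 2.2 Coupled and decoupled measures

Let $A\in\mathbb R^{m\times n}$ have independent $\mathcal N(0,1/n)$ entries, and fix $\sigma>0$. The *coupled measure* is
$$Z^{-1}\varphi_\sigma(y-Ax)\,\nu(dx,dy),\qquad Z=\int\varphi_\sigma(y-Ax)\,\nu(dx,dy). \tag{1}$$
We write $\langle\cdot\rangle$ for its expectation and put $u=(y-Ax)/\sigma$.

Let $\mathcal C$ be the cone of quadruples $\theta=(q,v,\hat q,\hat v)$ of positive semidefinite $r\times r$ matrices. Let $h\in\mathbb R^{n\times r}$ and $z\in\mathbb R^{m\times r}$ be standard Gaussian, independent of each other and of $A$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^{m\times r}$. The *decoupled measure* on $(x,y,\xi)$ is
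$$Z_\theta^{-1}\varphi_\sigma(y-\eta)\exp\{h\hat q^{1/2}\cdot x-x\hat v\cdot x/2\}\,\nu(dx,dy)\gamma(d\xi),\qquad \eta=zq^{1/2}+\xi v^{1/2}. \tag{2}$$
Its expectation is $\langle\cdot\rangle_\theta$, and here $u=(y-\eta)/\sigma$. Bars denote means under the measure in question, and $\mathbb E$ averages over $(A,h,z)$. Define $\mathcal F(\theta)=(q',v',\hat q',\hat v')$ by
$$
\begin{aligned}
q'&=\tfrac1n\mathbb E\,\bar x^T\bar x,& v'&=\tfrac1n\mathbb E\langle(x-\bar x)^T(x-\bar x)\rangle_\theta,\\
\hat q'&=\tfrac1n\mathbb E\,\bar u^T\bar u,& \hat v'&=\tfrac{\alpha}{\sigma}I-\tfrac1n\mathbb E\langle(u-\bar u)^T(u-\bar u)\rangle_\theta .
\end{aligned}
$$
The *replica symmetric equations* are $\theta=\mathcal F(\theta)$, and the associated free energy is
$$\mathcal P(\theta)=\tfrac1n\mathbb E\log Z_\theta+\tfrac12\operatorname{tr}\{\hat v(q+v)-\hat qv\}. \tag{3}$$
Neither $\mathcal F$ nor $\mathcal P$ involves $A$. They are defined at the given dimension, so no convergence assumption on $\Phi$ is needed.

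## 3 Decoupling

### 3.1 Interpolation between the two measures

Fix $\Phi\in\mathcal K(\kappa,L)$, $\theta\in\mathcal C$ and $s\in(0,1]$. For $t\in[0,s]$ put
$$\eta=\sqrt t\,Ax+\sqrt{s-t}\,(zq^{1/2}+\xi v^{1/2}),\qquad u=(y-\eta)/\sigma .$$
Let $\langle\cdot\rangle_t$ and $Z_t$ be the expectation and the normalising constant of the weight
$$\varphi_\sigma(y-\eta)\exp\{\sqrt{s-t}\,h\hat q^{1/2}\cdot x-(s-t)\,x\hat v\cdot x/2\} \tag{4}$$
with respect to $\nu\otimes\gamma$. At $t=0$ this is (2) with parameter $s\theta$. At $t=s$ it is (1) with $\sqrt sA$ in place of $A$, and it does not involve $\theta$. In this subsection, constants depend only on $\kappa,\sigma,L,r$ and an upper bound for $|\theta|$.

In the coordinates $(x,u,\xi)$ the measure has potential
$$V=\Phi(x,\eta+\sigma u)-\sqrt{s-t}\,h\hat q^{1/2}\cdot x+\tfrac{s-t}2\,x\hat v\cdot x+\tfrac\sigma2|u|^2+\tfrac12|\xi|^2 .$$
This is strongly convex with constant $\min(\kappa,\sigma,1)$, for every value of $(A,h,z)$.

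Consider the point with $(x,y)=\operatorname{prox}_\Phi(0)$ and $\xi=0$. By Definition 2.1, this point and a subgradient of $V$ at it both have norm at most
$$C\{\sqrt n(1+\|A\|)+|h|+|z|\}.$$
Let superscripts index independent copies (replicas) under $\langle\cdot\rangle_t$, and set $M=1+n^{-1}\sum_{\ell\le4}(|x^\ell|^2+|u^\ell|^2)$. Property 3 and the Gaussian tails of $\|A\|$, $|h|$ and $|z|$ give
$$\mathbb E\langle M^3\rangle_t\le C,\qquad \mathbb E\langle M^3\mathbf 1\{M>C\}\rangle_t\le C/n . \tag{5}$$

Property 3 also shows that averages of polynomials in $(x,u,\xi)$ grow at most polynomially in $(A,h,z)$, locally uniformly in the parameters. This justifies the differentiations and Gaussian integrations by parts below, and it shows that $\mathcal F$ is continuous. Property 2 gives $\operatorname{Cov}(u)\preceq I/\sigma$, so $\hat v'\succeq0$ and $\mathcal F$ maps $\mathcal C$ into itself.

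The overlaps and their candidate values are
$$
\begin{aligned}
R_{\ell\ell'}&=(x^\ell)^Tx^{\ell'}/n,& Q_{\ell\ell'}&=q+\delta_{\ell\ell'}v,\\
\hat R_{\ell\ell'}&=(u^\ell)^Tu^{\ell'}/n-\delta_{\ell\ell'}\,\alpha I/\sigma,& \hat Q_{\ell\ell'}&=\hat q-\delta_{\ell\ell'}\hat v .
\end{aligned}
$$
Put $D_{\ell\ell'}=R_{\ell\ell'}-Q_{\ell\ell'}$ and $\hat D_{\ell\ell'}=\hat R_{\ell\ell'}-\hat Q_{\ell\ell'}$, and define
$$T_{\ell\ell'}=D_{\ell\ell'}\cdot\hat D_{\ell\ell'},\qquad \Delta_{\ell\ell'}=|D_{\ell\ell'}|^2+|\hat D_{\ell\ell'}|^2 .$$
We write $\nabla_\ell=\nabla_{\eta^\ell}=-\sigma^{-1}\nabla_{u^\ell}$, regarded as an $m\times r$ array of derivatives.

**Theorem 3.1.** *Let $O$ be a polynomial in $(x^\ell,u^\ell)_{\ell\le k}$, or a Lipschitz function of $(x^\ell)_{\ell\le k}$. For $0<t<s$,*
$$\frac{d}{dt}\,\frac1n\mathbb E\log Z_t=\frac12\mathbb E\langle T_{11}-T_{12}\rangle_t+\frac12\operatorname{tr}\{\hat v(q+v)-\hat qv\}, \tag{6}$$
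$$\frac d{dt}\mathbb E\langle O\rangle_t=\frac n2\,\mathbb E\operatorname{Cov}_t(O,\mathcal T_k)+\mathbb E\langle\mathcal DO\rangle_t , \tag{7}$$
*where*
$$\mathcal T_k=\sum_{\ell,\ell'\le k}T_{\ell\ell'}-kT_{k+1,k+1}-2k\sum_{\ell\le k}T_{\ell,k+1}+k(k+1)T_{k+1,k+2},$$
$$\mathcal DO=\sum_{\ell,\ell'\le k}D_{\ell\ell'}\cdot\Big\{\tfrac12\nabla_\ell^T\nabla_{\ell'}O+(u^\ell)^T\nabla_{\ell'}O\Big\}-k\sum_{\ell\le k}D_{k+1,\ell}\cdot(u^{k+1})^T\nabla_\ell O .$$

*Proof.* Regard (4) as a function of $\mathsf A=\sqrt tA$, $\mathsf h=\sqrt{s-t}\,h$, $\mathsf z=\sqrt{s-t}\,z$ and $\lambda=s-t$. For a function $G$ of these variables, Gaussian integration by parts gives $\frac d{dt}\mathbb EG=\mathbb E\mathcal LG$, where
$$\mathcal L=\tfrac1{2n}\nabla^2_{\mathsf A}-\tfrac12\nabla^2_{\mathsf h}-\tfrac12\nabla^2_{\mathsf z}-\partial_\lambda$$
and $\nabla^2$ denotes the Laplacian.

Let $N_k(O)=Z_t^k\langle O\rangle_t$ be the unnormalised integral over $k$ replicas. On its integrand, $\mathcal L$ acts as follows.

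- The derivatives in $\mathsf A$ give $\frac12\sum R_{\ell\ell'}\cdot\nabla_\ell^T\nabla_{\ell'}$.
- The derivatives in $\mathsf z$, together with the derivative of $\sqrt\lambda\,\xi^\ell$ after integration by parts in $\xi^\ell$, give $-\frac12\sum Q_{\ell\ell'}\cdot\nabla_\ell^T\nabla_{\ell'}$.
- The derivatives of the exponential factor give multiplication by $-\frac n2\sum R_{\ell\ell'}\cdot\hat Q_{\ell\ell'}$.

On the product of the kernels $\varphi_\sigma$, the operator $\nabla_\ell$ acts as multiplication by $u^\ell$, and $\nabla_\ell^T\nabla_{\ell'}$ as multiplication by $n\hat R_{\ell\ell'}$. With $c_{\ell\ell'}=Q_{\ell\ell'}\cdot\hat Q_{\ell\ell'}$ we obtain
$$\mathcal LN_k(O)=N_k\Big[\sum_{\ell,\ell'\le k}\Big(\tfrac n2(T_{\ell\ell'}-c_{\ell\ell'})O+D_{\ell\ell'}\cdot\big\{\tfrac12\nabla_\ell^T\nabla_{\ell'}O+(u^\ell)^T\nabla_{\ell'}O\big\}\Big)\Big]. \tag{8}$$

Write $N=N_k(O)$ and $\Gamma(F,G)=\mathcal L(FG)-F\mathcal LG-G\mathcal LF$. Since $NZ_t=N_{k+1}(O)$, the quantity $\Gamma(N,Z_t)$ consists of the terms of (8), for $k+1$ replicas, that link replica $k+1$ to the others. In particular, $\Gamma(Z_t,Z_t)=nN_2(T_{12}-c_{12})$. The chain rule reads
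$$\mathcal L\log Z_t=\frac{\mathcal LZ_t}{Z_t}-\frac{\Gamma(Z_t,Z_t)}{2Z_t^2},$$
$$\mathcal L\frac N{Z_t^k}=\frac{\mathcal LN}{Z_t^k}-\frac{kN\mathcal LZ_t+k\Gamma(N,Z_t)}{Z_t^{k+1}}+\frac{k(k+1)N\,\Gamma(Z_t,Z_t)}{2Z_t^{k+2}} .$$

The first identity gives (6). The second gives (7) with $\langle O\mathcal T_k\rangle_t$ in place of the covariance, and with additional terms in $c_{\ell\ell'}$. The coefficients of the diagonal terms in $\mathcal T_k$ sum to zero. So do those of the off-diagonal terms, because $k(k-1)-2k^2+k(k+1)=0$. Hence the terms in $c_{\ell\ell'}$ cancel, and $\langle\mathcal T_k\rangle_t=0$ for every $(A,h,z)$. This proves (7). ∎

The next result shows that any solution of the equations describes the overlaps along the whole path.

**Theorem 3.2.** *Suppose that $\theta=\mathcal F(s\theta)$. Then $\mathbb E\langle\Delta_{11}+\Delta_{12}\rangle_t\le C/n$ for all $t\in[0,s]$.*

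*Proof.* Put $O=\Delta_{11}+\Delta_{12}$, $d(t)=\mathbb E\langle O\rangle_t$ and $S=\sum_{\ell,\ell'\le4}\Delta_{\ell\ell'}$. By symmetry, $\mathbb E\langle S\rangle_t\le12\,d(t)$.

*The initial value.* Let $F$ be an entry of $D_{11},D_{12},\hat D_{11}$ or $\hat D_{12}$. The equation $\theta=\mathcal F(s\theta)$ says precisely that $\mathbb E\langle F\rangle_0=0$. The gradient of $F$ in the variables $(x^\ell,u^\ell)$ satisfies $|\nabla F|^2\le CM/n$. Property 1 therefore gives $\operatorname{Var}_0F\le C\langle M\rangle_0/n$. Moreover,
$$\nabla_h\langle F\rangle_0=\sqrt s\sum_{\ell\le2}\operatorname{Cov}_0(F,x^\ell)\,\hat q^{1/2},$$
$$\nabla_z\langle F\rangle_0=\sqrt s\sum_{\ell\le2}\big\{\operatorname{Cov}_0(F,u^\ell)+\langle\nabla_\ell F\rangle_0\big\}q^{1/2}.$$
By Property 1, both have squared norm at most $C\langle M\rangle_0/n$. The Gaussian Poincaré inequality in $(h,z)$ and (5) give $d(0)\le C/n$.

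*The derivative.* The functions $O$ and $T_{\ell\ell'}$, for $\ell,\ell'\le4$, are quadratic in the deviations $D$ and $\hat D$. Hence
$$|\nabla O|^2+|\nabla T_{\ell\ell'}|^2\le CMS/n. \tag{9}$$
Applying Property 1 to both arguments of the covariance gives
$$n\,|\operatorname{Cov}_t(O,\mathcal T_2)|\le C\langle MS\rangle_t .$$
Next, (9) gives $|(u^\ell)^T\nabla_{\ell'}O|\le CM\sqrt S$. Each second derivative of an entry of $\hat R$ is at most $C/n$, and $\nabla_\ell^T\nabla_{\ell'}$ sums over $m\le Ln$ rows. Thus
$$|\nabla_\ell^T\nabla_{\ell'}O|\le C(\sqrt S+M/n),$$
and consequently $|\mathcal DO|\le C(MS+M/n)$.

Finally, $S\le CM^2$, so splitting according to the size of $M$ in (5) yields
$$\mathbb E\langle MS\rangle_t\le C\,d(t)+C/n. \tag{10}$$
Equation (7) now gives $d'(t)\le Cd(t)+C/n$, and Gronwall's lemma completes the proof. ∎

### 3.2 The replica symmetric formula

#### 3.2.1 Existence, uniqueness and free energy

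From here until Section 3.2.3, constants depend only on $\kappa,\sigma,L$ and $r$.

**Theorem 3.3.** *Let $\Phi\in\mathcal K(\kappa,L)$. The equation $\theta=\mathcal F(\theta)$ has exactly one solution $\theta^*\in\mathcal C$, and $|\theta^*|\le C$. The coupled measure satisfies*
$$\Big|\frac1n\mathbb E\log Z-\mathcal P(\theta^*)\Big|\le\frac Cn,\qquad \mathbb E\Big|\frac1n\log Z-\mathcal P(\theta^*)\Big|^2\le\frac Cn,$$
*and $\mathbb E\langle\Delta_{11}+\Delta_{12}\rangle\le C/n$, where the $\Delta$'s are formed with $\theta^*$.*

*Proof.* For $j\ge1$ consider the direct sum
$$\Phi^{\oplus j}(x,y)=\sum_{i\le j}\Phi(x_i,y_i),$$
in dimensions $(jn,jm)$. It belongs to $\mathcal K(\kappa,L)$. Its decoupled measure is a product of $j$ independent copies of (2), so it has the same functions $\mathcal F$ and $\mathcal P$ as $\Phi$.

Suppose that $\theta=\mathcal F(s\theta)$ for some $s\in(0,1]$. Apply Theorem 3.2 to $\Phi^{\oplus j}$ at $t=s$ and let $j\to\infty$. The means of $R_{12},R_{11},\hat R_{12},\hat R_{11}$ converge respectively to $q$, $q+v$, $\hat q$, $\hat q-\hat v$. At $t=s$ the measure does not involve $\theta$. Therefore there is at most one solution for each $s$. For the same reason, (5) holds at $t=s$ with a constant independent of $\theta$. Hence every solution satisfies $|\theta|\le C_0$, with $C_0$ independent of $s$.

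The continuous map
$$p\mapsto\frac{\mathcal F(p)}{\max\{1,|\mathcal F(p)|/(C_0+1)\}}$$
sends the compact convex set $\{p\in\mathcal C:|p|\le C_0+1\}$ into itself. By Brouwer's theorem it has a fixed point $p=s\mathcal F(p)$, with $s\in(0,1]$. Then $\theta=p/s$ satisfies $\theta=\mathcal F(s\theta)$, so $|p|\le C_0$. Since $s<1$ would force $|p|=C_0+1$, we have $s=1$. This proves existence.

Now take $s=1$ and $\theta=\theta^*$. Theorem 3.2 gives the overlap bound. Integrating (6) and using $|T_{\ell\ell'}|\le\Delta_{\ell\ell'}/2$ gives the first estimate. Finally, $\nabla_A\log Z=\langle ux^T\rangle$, so the Gaussian Poincaré inequality and (5) yield
$$\operatorname{Var}(\log Z)\le n^{-1}\mathbb E\langle|u|^2|x|^2\rangle\le Cn .$$
This gives the second estimate. ∎

#### 3.2.2 Statistics of the measure

**Theorem 3.4.** *Let $\Phi\in\mathcal K(\kappa,L)$, and let $\psi(x^1,\dots,x^k)$ be $n^{-1/2}$-Lipschitz. Then*
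$$\mathbb E\big\langle\,|\psi-\mathbb E\langle\psi\rangle_{\theta^*}|\,\big\rangle\le Ck^2n^{-1/2}.$$
*If $\psi_0(x)$ is $n^{-1/2}$-Lipschitz, then*
$$\mathbb E\big|\psi_0(\langle x\rangle)-\mathbb E\psi_0(\langle x\rangle_{\theta^*})\big|\le Cn^{-1/8}.$$

*Proof.* Interpolate with $s=1$ and $\theta=\theta^*$, and put $O=|\psi-\mathbb E\langle\psi\rangle_{\theta^*}|$. The argument for the initial value in Theorem 3.2 gives $\mathbb E\langle O\rangle_0\le C\sqrt{k/n}$.

Since $O$ does not involve $u$, we have $\mathcal DO=0$. Property 1 gives $\operatorname{Var}_tO\le C/n$. Property 1, (9), (10) and Theorem 3.2 give
$$\mathbb E\operatorname{Var}_tT_{\ell\ell'}\le C/n^2 .$$
The absolute values of the coefficients of $\mathcal T_k$ sum to at most $6k^2$. Thus (7) is bounded by $Ck^2n^{-1/2}$, which proves the first claim.

For the second, take $\psi=\psi_0(k^{-1}\sum_\ell x^\ell)$, which is $(nk)^{-1/2}$-Lipschitz. By Property 1, under either measure it differs from $\psi_0(\bar x)$ by at most $Ck^{-1/2}$ in mean. The total error is at most $C(k^{3/2}n^{-1/2}+k^{-1/2})$. Choose $k=\lceil n^{1/4}\rceil$. ∎

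#### 3.2.3 Removal of the smoothing

When the domain of $\Phi$ has non-empty interior, $Z=(\pi*\varphi_\sigma)(0)$, where
$$\pi(w)=\int e^{-\Phi(x,Ax+w)}\,dx .$$
This function is log-concave by Prékopa's theorem, and $\pi(0)$ is the unsmoothed integral.

**Theorem 3.5.** *Let $m\le Ln$, and let $\pi$ be a log-concave function on $\mathbb R^{m\times r}$ with $|\log\pi(w)|\le Ln$ for $|w|\le\sqrt n/L$. There are $C$ and $\sigma_0>0$, depending only on $L$ and $r$, such that for $\sigma\le\sigma_0$*
$$|\log(\pi*\varphi_\sigma)(0)-\log\pi(0)|\le C\sqrt\sigma\,n+\log2 .$$

*Proof.* By concavity, $\log\pi$ is $4L^2\sqrt n$-Lipschitz on the ball of radius $\sqrt n/(2L)$. A supergradient $p$ at zero therefore has $|p|\le4L^2\sqrt n$. The inequality $\pi(w)\le\pi(0)e^{p\cdot w}$ gives $(\pi*\varphi_\sigma)(0)\le\pi(0)e^{\sigma|p|^2/2}$.

For the lower bound, the ball of radius $\sqrt{2\sigma mr}$ has $\varphi_\sigma$-measure at least $1/2$. For small $\sigma$ it lies in the region where the Lipschitz bound holds. ∎

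Consequently, if this hypothesis holds with probability tending to one, then
$$\frac1n\log\int e^{-\Phi(x,Ax)}dx=\mathcal P(\theta^*)+O(\sqrt\sigma)+o_{\mathbb P}(1)$$
for each fixed small $\sigma$, with an $O(\sqrt\sigma)$ term that is uniform in $n$. Section 4.2 verifies the hypothesis in a problem with hard constraints.

## 4 Applications

In this section $r=1$.

### 4.1 Bayesian regression with non-separable priors

Let $Y=Ax_\star+\varepsilon$, with a fixed signal $x_\star$ and a fixed noise vector $\varepsilon$. Consider the posterior density proportional to
$$\exp\{-f(x)-|Y-Ax|^2/2\sigma\}.$$
Assume that $f$ is lower semicontinuous and $\kappa$-strongly convex, that $m\le Ln$, and that $x_\star$, $\varepsilon$ and the minimiser of $f$ have norm $O(\sqrt n)$. For example, $f$ may be $\kappa|x|^2/2$ plus a total-variation norm, a nuclear norm, or the indicator of the monotone or positive semidefinite cone.

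After translation by $x_\star$, the posterior is (1) with
$$\Phi(x,y)=f(x_\star+x)+\iota_{\{\varepsilon\}}(y).$$
Non-expansiveness of the proximity mapping shows that $\Phi\in\mathcal K(\kappa,L')$ for a constant $L'$. The integral over $\xi$ in (2) is Gaussian, and gives
$$\hat v'=\frac{\alpha}{v+\sigma},\qquad \hat q'=\frac{|\varepsilon|^2/n+\alpha q}{(v+\sigma)^2}. \tag{11}$$
At a solution, put $\tau=1/\hat v$ and $\rho=\tau\sqrt{\hat q}$. Undoing the translation, the decoupled law of $x$ is the denoising posterior
$$\mu_h(dx)\propto\exp\{-f(x)-|x-x_\star-\rho h|^2/2\tau\}\,dx .$$

**Corollary 4.1.** *The equations*
$$\alpha\rho^2=\frac{|\varepsilon|^2}m+\frac1n\mathbb E|\operatorname{mean}(\mu_h)-x_\star|^2,\qquad \alpha\tau=\sigma+\frac1n\mathbb E\operatorname{tr}\operatorname{Cov}(\mu_h)$$
*have exactly one solution with $\rho\ge0$ and $\tau>0$. Up to errors of order $n^{-1/2}$ in $L^2$, the posterior mean has squared error $\alpha\rho^2-|\varepsilon|^2/m$ per coordinate, and the average posterior variance is $\alpha\tau-\sigma$.*

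This is Theorem 3.3 with (11) substituted. Theorem 3.4 likewise transfers any Lipschitz loss from the regression posterior to $\mu_h$. The parameter $\rho^2$ is the actual noise variance of the equivalent denoising problem, and $\tau$ is the variance that the posterior assumes. Designs $A\Sigma^{1/2}$, with the spectrum of $\Sigma$ bounded above and away from zero, reduce to this case by the substitution $x\mapsto\Sigma^{1/2}x$.

### 4.2 Volumes of random sections of convex bodies

Let $B$ denote the Euclidean unit ball, let $K\subset\mathbb R^n$ be a convex body, and let $E=\ker A$, a uniformly random subspace of codimension $m$. The body need not be symmetric, and the origin may lie on its boundary or outside it. We assume that
$$K\subset L\sqrt n\,B,\qquad \operatorname{vol}K\ge L^{-n},\qquad m\ge n/L, \tag{12}$$
and that some measurable $X:\mathbb R^n\to K$ satisfies
$$\mathbb E[h\cdot X(h)]\ge\{m\,\mathbb E|X(h)|^2\}^{1/2}+n/L . \tag{13}$$
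Condition (13) is Gordon's condition for $E$ to meet $K$, with a margin. By the Cauchy–Schwarz inequality it implies $\sqrt\alpha\le1-L^{-2}$.

For $\rho\ge0$, $\tau>0$ and $\sigma\ge0$, define the restricted Gaussian measure
$$\mu_h(dx)\propto\mathbf 1_K(x)\exp\{-|x-\rho h|^2/2\tau-\sigma|x|^2/2\}\,dx .$$
Let $H_\sigma(\rho,\tau)$ be its expected differential entropy divided by $n$. Consider the equations
$$\alpha\rho^2=\frac1n\mathbb E|\operatorname{mean}(\mu_h)|^2,\qquad \alpha\tau=\sigma+\frac1n\mathbb E\operatorname{tr}\operatorname{Cov}(\mu_h). \tag{14}$$

**Theorem 4.1.** *Assume (12) and (13). For each $\sigma>0$, the system (14) has exactly one solution. As $\sigma\downarrow0$ these solutions stay in a compact subset of $\{\rho\ge0,\tau>0\}$, and every limit point $(\rho,\tau)$ solves (14) with $\sigma=0$. For any such point,*
$$\frac1n\log\operatorname{vol}_{n-m}(K\cap E)=H_0(\rho,\tau)-\frac\alpha2\log(2\pi e\,\alpha\tau)-\frac{1-\alpha}2\log(1-\alpha)+o_{\mathbb P}(1). \tag{15}$$
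*The error tends to zero in probability as $n\to\infty$, uniformly over $K$ and $m$ for fixed $L$.*

*Proof.* Constants here depend only on $L$. Take
$$\Phi_\sigma(x,y)=\iota_K(x)+\sigma|x|^2/2+\iota_{\{0\}}(y)\in\mathcal K(\sigma,L).$$
By (11) with $\varepsilon=0$, its replica symmetric equations are (14), so they have a unique solution. Write $\mathcal P_\sigma$ for its free energy.

*Step 1: feasibility.* Let $G=\sqrt nA$, and let $g\in\mathbb R^m$ and $g_0\in\mathbb R$ be further independent standard Gaussians. Gordon's (1985) inequality gives
$$\mathbb E\min_{|a|=1}\max_{x\in K}\{a\cdot Gx+g_0|x|\}\ge\mathbb E\min_{|a|=1}\max_{x\in K}\{|x|\,g\cdot a+h\cdot x\}.$$
Choosing $x=X(h)$ shows that the right side is at least $n/L$. Hence $\min_a\max_x a\cdot Ax$ has mean at least $\sqrt n/L-L$. It is also an $L$-Lipschitz function of $G$. Put $\delta=1/(2L)$. For large $n$, with probability at least $1-Ce^{-cn}$,
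$$AK\supset\delta\sqrt n\,B,\qquad\|A\|\le3 .$$
On this event the smallest singular value of $A$ is at least $\delta/L$.

Let $p$ be the density of the image under $A$ of Lebesgue measure on $K$:
$$p(w)=\operatorname{vol}_{n-m}\{x\in K:Ax=w\}\big/\sqrt{\det AA^T}.$$
A ball of radius $O(\sqrt n)$ in dimension at most $n$ has volume at most $C^n$. Thus $p\le C^n$. Since $AK\subset3L\sqrt n\,B$ and $\operatorname{vol}K\ge L^{-n}$, there is also a point $w^*$ with $|w^*|\le3L\sqrt n$ and $p(w^*)\ge C^{-n}$.

Put $\lambda=\delta/(6L+2\delta)$. Every $w$ with $|w|\le\delta\sqrt n/2$ can be written as $\lambda w^*+(1-\lambda)w'$ with $|w'|\le\delta\sqrt n$. By Brunn's theorem, $p^{1/(n-m)}$ is concave on $AK$, so $p(w)\ge\lambda^np(w^*)$. Theorem 3.5 therefore applies to $p$. The factor $e^{-\sigma|x|^2/2}$ changes $n^{-1}\log Z$ by at most $\sigma L^2/2$. Combining this with Theorem 3.3 gives, for each fixed small $\sigma$,
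$$|n^{-1}\log p(0)-\mathcal P_\sigma|\le C\sqrt\sigma+o_{\mathbb P}(1), \tag{16}$$
uniformly in $K$ and $m$.

*Step 2: the limit $\sigma\downarrow0$.* The product $K^j$, with codimension $jm$, satisfies (12) and (13) with the same $L$. It also has the same $\mathcal P_\sigma$. Apply (16) to $K^j$ and let $j\to\infty$. For all small $\sigma'\le\sigma$ we obtain
$$|\mathcal P_\sigma|\le C,\qquad|\mathcal P_\sigma-\mathcal P_{\sigma'}|\le C\sqrt\sigma .$$
So $\mathcal P_0=\lim_{\sigma\downarrow0}\mathcal P_\sigma$ exists, with $|\mathcal P_\sigma-\mathcal P_0|\le C\sqrt\sigma$. Returning to (16) and taking $\sigma$ small before $n$ large gives
$$n^{-1}\log p(0)=\mathcal P_0+o_{\mathbb P}(1).$$

*Step 3: identification of the limit.* Gaussian integration by parts gives $n^{-1}\mathbb E[\sqrt{\hat q}\,h\cdot\bar x]=\hat qv$. The integral over $x$ therefore contributes
$$H_\sigma+\hat qv-(\sigma+\hat v)(q+v)/2$$
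to $n^{-1}\mathbb E\log Z_\theta$. The integral over $\xi$ contributes
$$-\tfrac\alpha2\log\{2\pi(v+\sigma)\}-\hat q(v+\sigma)/2 .$$
Substituting in (3) yields
$$\mathcal P_\sigma=H_\sigma-\frac\alpha2\log(2\pi\alpha\tau)-\frac\sigma2\Big(q+v+\frac{\rho^2}{\tau^2}\Big). \tag{17}$$

Since $q+v\le L^2$, both $\rho$ and $\tau$ are bounded above. The Gaussian entropy bound and Jensen's inequality give $H_\sigma\le\frac12\log(2\pi e\,\alpha\tau)$. Hence
$$-C\le\mathcal P_\sigma\le\tfrac{1-\alpha}2\log(\alpha\tau)+C,$$
and $\tau$ is bounded away from zero. By continuity, every limit point solves (14) with $\sigma=0$, and (17) gives
$$\mathcal P_0=H_0(\rho,\tau)-\tfrac\alpha2\log(2\pi\alpha\tau).$$

Finally, $\det AA^T$ is distributed as a product of independent variables $\chi^2_{n-i}/n$, for $0\le i<m$. Thus
$$n^{-1}\log\det AA^T=-(1-\alpha)\log(1-\alpha)-\alpha+o_{\mathbb P}(1).$$
Since $\operatorname{vol}_{n-m}(K\cap E)=p(0)\sqrt{\det AA^T}$, formula (15) follows. ∎

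As a check, take $K=\sqrt n\,B$. Symmetry and uniqueness give $\rho=0$. For fixed $\alpha$ and $n\to\infty$, we have $\tau\to1/\alpha$ and $H_0\to\frac12\log(2\pi e)$. The right side of (15) tends to $\frac{1-\alpha}2\log\{2\pi e/(1-\alpha)\}$, which is the correct value for a ball of radius $\sqrt n$ in dimension $(1-\alpha)n$.

## 5 Conclusion

We have shown that a log-concave measure coupled through a Gaussian matrix is described by a decoupled measure with four $r\times r$ parameters, without any separability assumption. The parameters are the unique solution of equations posed at the given dimension. They determine the normalising constant, the overlaps and the Lipschitz statistics of the measure. As consequences, Bayesian regression with a strongly log-concave prior reduces to denoising with the same prior, and the volume of a random section reduces to the entropy of a Gaussian restricted to the body.

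The results have three limitations. The constants from Gronwall's lemma deteriorate rapidly as $\kappa$ or $\sigma$ tends to zero, so for hard constraints we obtain convergence of the free energy without a polynomial rate. At $\sigma=0$ we select a solution of (14) by a limit, and do not prove that it is the only one. Lastly, the matrix is assumed Gaussian. Extending the formula to other ensembles will require further conditions on $\Phi$, since a general convex potential can be sensitive to individual columns of $A$.
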